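\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\bs}{\setminus}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{$k$-Edge-Connectivity: Splitting with Constant Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the edge-connectivity splitting problem, the edges of a $k$-edge-connected graph must be divided between two spanning subgraphs, both as highly connected as possible. We show that there is a constant $C$ such that both can always be made $(k/2-C)$-edge-connected. This proves the \emph{splitting hypothesis} of Bang-Jensen and Yeo from 2004; the best bound in the literature was $k/3-o(k)$. It follows that for every $m$ the graph splits into $m$ spanning subgraphs of edge-connectivity $k/m-O(1)$. The proof is elementary. We decompose the graph along cuts whose two sides each contain nearly $k/2$ disjoint spanning trees, and then apply iterated rounding to the decomposition.
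\end{abstract}

\section{Introduction}
For positive integers $A$ and $B$, let $f(A,B)$ be the smallest edge-connectivity which guarantees that the edges of a multigraph can be partitioned into an $A$-edge-connected and a $B$-edge-connected spanning subgraph. The two subgraphs share the edges of a minimum cut, so $f(A,B)\ge A+B$. The question is whether much more is ever needed. Bang-Jensen \& Yeo~\cite{BJY} asked whether $f(k,k)\le 2k+O(1)$, and DeVos~\cite{DeVos} proposed the sharper bound $f(A,B)\le A+B+2$. Pritchard~\cite{Pri} named the first statement the \emph{splitting hypothesis}. He showed that it would bound the integrality gap of the cut LP for the $k$-edge-connected spanning multi-subgraph problem ($k$-ECSM) by $1+O(1/k)$, and that it would imply his conjecture $f(A,1)=A+o(A)$.

Both of these consequences have since been proved by other means. Hershkowitz, Klein \& Zenklusen~\cite{HKZ} round any fractionally $k$-edge-connected graph to a $(k-10)$-edge-connected one at no extra cost; see \cite{KS,NC} for better constants. This controls the chosen edges but not the ones left behind. A recent manuscript of OpenAI~\cite{OAI} proves the strong thin tree conjecture, which gives $f(A,1)\le A+O(1)$, and Klein, Olver \& Yeoh~\cite{KOY} give a combinatorial proof that $f(A,1)\le A+O(A/\sqrt{\log A})$. The hypothesis itself has remained open. The theorem of Nash-Williams and Tutte~\cite{NW,Tutte} gives $f(k,k)\le 4k$. The best bound we know of in the literature is $f(k,k)\le 3k+o(k)$, which is derived in~\cite{KOY} from the methods of~\cite{OAI}.

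\subsection{Contributions}
\subsubsection{The Splitting Hypothesis (Sections \ref{sec:tree}--\ref{sec:round})}
Graphs are finite and loopless, and may have parallel edges. For real $k$, a graph is $k$-edge-connected if each of its cuts has at least $k$ edges. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $C=1.5\cdot 10^6$ and let $\frac13\le p\le\frac23$. The edges of every $k$-edge-connected graph can be partitioned into a $(pk-C)$-edge-connected spanning subgraph and a $((1-p)k-C)$-edge-connected spanning subgraph. In particular $f(k,k)\le 2k+2C$ for all $k$.

Moreover, the partition can be drawn at random so that each edge lies in the first subgraph with probability exactly $p$.
\end{theorem}

We have not tried to make $C$ small. The only outside theorem in the proof is that of Nash-Williams and Tutte. In particular, we use no thin trees and no spectral methods.

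\subsubsection{Many Parts and Unequal Parts (Section \ref{sec:cons})}
Since the loss in Theorem~\ref{thm:main} is additive, the theorem can be iterated.

\begin{cor}\label{cor:many}
For every $m\ge1$, the edges of a $k$-edge-connected graph can be partitioned into $m$ spanning subgraphs, each $(k/m-3C)$-edge-connected.
\end{cor}

\begin{cor}\label{cor:unequal}
For all $A\ge B\ge 1$ we have $f(A,B)\le A+B+O(1+\log(A/B))$.
\end{cor}

Thus the bound of DeVos is right up to the additive constant whenever $A$ and $B$ have the same order.

\subsubsection{Approach}
It is natural to start with every edge fractionally red and blue, and to apply iterated rounding to the cut constraints of both colours. The difficulty is that the tight constraints then form \emph{two} laminar families, one per colour. Together they can have more members than there are fractional edges.

We instead fix one tree of cuts in advance and use it for both colours. It consists of a maximal cross-free family of cuts whose two sides each contain $k/2-O(1)$ disjoint spanning trees. Any cut that crosses this family contains two disjoint ``halves,'' which can be protected separately. Any other cut belongs to a single node of the tree, and maximality forces it to exceed $k$ by an amount linear in the number of its vertices at that node. This surplus pays for a constant rounding error at every vertex, and so we can afford to enforce very few constraints at each node.

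Several ingredients have precedents. The rounding is a walk in the style of Beck \& Fiala~\cite{BF}. Its counting argument descends from Jain's~\cite{Jain}, and dropping a tree constraint with few fractional variables is as in~\cite{KPP}. Certifying a cut by two halves is in the spirit of the analysis in~\cite{HKZ}. Nested families of highly connected subgraphs are central to~\cite{AOG,OAI}, and decomposing along tight sets is standard for the spanning tree polytope~\cite{Goe,SL}. Lemma~\ref{lem:mincut} uses a minimum cut as in Gomory \& Hu~\cite{GH}.

\section{Decomposing the Graph}\label{sec:tree}
We write $\delta(A)$ for the set of edges leaving a vertex set $A$, and $d(A)=|\delta(A)|$. The edges inside $A$ form $E(A)$, and those between disjoint sets $A,A'$ form $E(A:A')$. For edge weights $w$ we abbreviate $w(E(A:A'))$ to $w(A:A')$. A set $T$ \emph{splits} a set $X$ if both $X\cap T$ and $X\bs T$ are nonempty.

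The proof uses the constants
\[
D=100,\qquad M=5000,\qquad \eta=30000,\qquad \Lambda=2200000.
\]
With $\gamma=D+1+2M+2\eta$, they satisfy
\begin{equation}\label{eq:const}
M\ge 48D,\qquad \eta\ge\tfrac52(D+1+2M),\qquad \Lambda\ge 30\gamma .
\end{equation}
Fix a $k$-edge-connected graph $G=(V,E)$. We may assume that $k$ is an integer, that $|V|\ge3$, and that $k\ge\Lambda+2$, since for smaller $|V|$ or $k$ the theorem is trivial. Put $t=\lfloor (k-\Lambda)/2\rfloor$.

A nonempty vertex set is \emph{packed} if the subgraph it induces has $t$ edge-disjoint spanning trees. Singletons are packed. By the Nash-Williams/Tutte theorem~\cite{NW,Tutte}, a set is packed if and only if every partition of it into $m+1$ parts has at least $tm$ edges between different parts. We use two standard facts.
\begin{itemize}
\item Contracting a subset of a packed set leaves it packed. Conversely, a set is packed if it becomes packed when some disjoint packed subsets of it are contracted.
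\item If $|E(A)|>t(|A|-1)$ for a nonempty set $A$, then $A$ contains a packed set with at least two vertices. Indeed, take a minimal $X\subseteq A$ with $|X|\ge2$ and $|E(X)|\ge t(|X|-1)$. Each nonempty $Z\subsetneq X$ has $|E(Z)|\le t(|Z|-1)$, and the partition condition follows by subtraction.
\end{itemize}

\begin{lemma}\label{lem:mincut}
Let $X$ and $Y$ be disjoint packed sets in a $k$-edge-connected graph. Then both sides of a minimum cut separating $X$ from $Y$ are packed.
\end{lemma}
\begin{proof}
Let $S$ be the side containing $X$, and let $\overline S$ be the other side. Consider a partition $Z_0,\dots,Z_m$ of $S$ with $X\subseteq Z_0$ and $m\ge1$, and put $Z=S\bs Z_0$. Minimality gives $d(Z_0)\ge d(S)$, that is, $|E(Z:Z_0)|\ge|E(Z:\overline S)|$. Hence $|E(Z:Z_0)|\ge d(Z)/2$. The number of edges between different parts is therefore
\[
\tfrac12\Bigl(\sum_{i=1}^m d(Z_i)-d(Z)\Bigr)+|E(Z:Z_0)|\ \ge\ \tfrac12\sum_{i=1}^m d(Z_i)\ \ge\ tm .
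\]
So $S$ is packed once $X$ is contracted, and thus $S$ is packed. The argument for $\overline S$ is symmetric.
\end{proof}

Call a cut of $G$ \emph{firm} if each of its sides is packed and has at least two vertices. Two cuts \emph{cross} if a side of one splits both sides of the other. Fix a maximal family of pairwise non-crossing firm cuts. Together with the single-vertex cuts, this family is represented in the usual way by a tree $\T$. The leaves of $\T$ are the vertices of $G$, its other nodes have degree at least $3$, and its edges correspond to the cuts. For an edge $g$ of $\T$, we write $\delta_g\subseteq E$ for the corresponding cut.

The non-leaf nodes of $\T$ are called \emph{bags}. For a bag $N$, the graph $Q_N$ is obtained from $G$ by contracting the set of leaves of each component of $\T-N$ to one vertex. It is $k$-edge-connected and has at least three vertices. Each of its vertices corresponds to a tree edge at $N$ and stands for a packed set of $G$. A vertex is \emph{compound} if that set is not a singleton.

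\begin{lemma}\label{lem:bag}
Let $Q=Q_N$ have vertex set $W$, and let $\varnothing\ne A\subsetneq W$. Then, in $Q$:
\begin{enumerate}
\item[(a)] $d(A)\ge k+\Lambda(\min\{|A|,|W\bs A|\}-1)$;
\item[(b)] $d(A)\ge\min\{d(u),d(v)\}$ for all $u\in A$ and $v\in W\bs A$;
\item[(c)] $W\bs\{c\}$ is packed for every compound vertex $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
No cut of $Q$ has two packed sides with at least two vertices each. Such a cut would give a firm cut of $G$ that is not in our family and crosses none of its members, contrary to maximality.

By Lemma~\ref{lem:mincut}, it follows that $Q$ has no two disjoint packed sets with at least two vertices each. So one of $A$ and $W\bs A$, say $Z$, has $|E(Z)|\le t(|Z|-1)$. Then
\[
d(A)=d(Z)\ge k|Z|-2t(|Z|-1)\ge k+\Lambda(|Z|-1),
\]
which proves (a). Applying Lemma~\ref{lem:mincut} to $\{u\}$ and $\{v\}$ shows that a minimum $u$-$v$ cut has a singleton side, which proves (b). Finally, the tree edge of a compound vertex represents a firm cut, which proves (c).
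\end{proof}

Say that weights $w\in[0,1]^E$ are \emph{$\kappa$-good at $N$} if
\begin{enumerate}
\item[(i)] every cut of $Q_N$ has weight at least $2\kappa$, and
\item[(ii)] for every compound vertex $c$, every cut of $Q_N-c$ has weight at least $\kappa$.
\end{enumerate}
The next lemma lets us work bag by bag without any accumulation of errors.

\begin{lemma}\label{lem:glue}
If $w$ is $\kappa$-good at every bag, then every cut of $G$ has weight at least $2\kappa$.
\end{lemma}
\begin{proof}
Let $\varnothing\ne T\subsetneq V$. Call a tree edge \emph{crossed} if $T$ splits both of its sides.

First suppose that no tree edge is crossed. If $T$ splits neither side of some tree edge, then $T$ is one of these sides, so it is a cut of some $Q_N$. Otherwise, direct each tree edge towards its split side and take a sink $N$. This is a bag, and $T$ splits no set contracted in $Q_N$, so again $T$ is a cut of $Q_N$. In both cases (i) applies.

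Now suppose that some tree edge is crossed, and take a maximal path of crossed edges. Its ends $N_1$ and $N_2$ are bags. Let $g_i$ be the path edge at $N_i$, let $V_i\subseteq V$ be the side of $g_i$ towards $N_i$, and let $c_i$ be the vertex of $Q_{N_i}$ standing for $V\bs V_i$. As $T$ splits $V\bs V_i$, the vertex $c_i$ is compound.

Any other tree edge at $N_i$ is not crossed. Its side towards $N_i$ contains $V\bs V_i$ and is split, so its other side is not split. Since $T$ splits $V_i$, it therefore induces a cut of $Q_{N_i}-c_i$. By (ii), the edges of $\delta(T)$ inside $V_i$ have weight at least $\kappa$. The sets $V_1$ and $V_2$ are disjoint, so $w(\delta(T))\ge2\kappa$.
\end{proof}

\section{Protecting One Bag}\label{sec:bag}
In this section we fix a bag $N$ and one colour. We write $Q=Q_N$, $W=V(Q)$ and $n=|W|$, and all degrees and cuts are taken in $Q$. The weights $w$ of the colour begin at a common value $q\in[\frac13,\frac23]$ and change in steps, always remaining in $[0,1]$. An edge is \emph{fractional} if $0<w_e<1$, and only fractional edges ever change. We give rules which keep $w$ good at $N$, and under which the only equations imposed concern large sets of fractional edges.

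\subsection{Budgets and Hierarchies}
A \emph{budget} consists of a set $U\subseteq W$ with $|U|\ge2$, a family of nonempty \emph{admissible} subsets of $U$, and a real function $b$ on that family. The family contains the singletons and is closed under taking nonempty subsets. We require that at the start $w(E(A))\le b(A)$ for all admissible $A$, with equality for $A=U$ if $U$ is admissible.

For each budget we maintain a \emph{hierarchy}: a laminar family of \emph{clusters}, which initially consists of $U$ and its singletons. Let $X$ be a cluster with $|X|\ge2$.
\begin{itemize}
\item The \emph{blocks} of $X$ are the maximal clusters properly contained in $X$.
\item A \emph{piece} of $X$ is a nonempty union of its blocks.
\item The \emph{level} $L(X)$ is the set of edges joining different blocks of $X$.
\end{itemize}
The \emph{nominal weight} of a piece $A$ of $X$ is
\[
\widehat w_X(A)=w(L(X)\cap E(A))+\sum b(Y),
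\]
where the sum is over the blocks $Y\subseteq A$ with $|Y|\ge2$. Each level is \emph{open} or \emph{closed}, and the initial level is open. The rules are as follows.
\begin{enumerate}
\item[(R1)] While $L(X)$ is open, each step leaves $w(L(X))$ unchanged and preserves $\widehat w_X(A)\le b(A)$ for all admissible pieces $A$ of $X$.
\item[(R2)] Suppose that $L(X)$ is open, and that an admissible piece $A\ne X$ with at least two blocks has $\widehat w_X(A)=b(A)$. Then $A$ becomes a cluster. The old level of $X$ is divided into $L(A)$ and the new $L(X)$, and both are open.
\item[(R3)] An open level with at most $M$ fractional edges is closed permanently.
\end{enumerate}
After (R2), every piece of $A$ or of $X$ is a former piece of $X$ with the same nominal weight, so the inequalities in (R1) still hold.

Call a cluster \emph{saturated} if it is admissible and has at least two vertices. Every non-singleton cluster other than $U$ is saturated. A saturated cluster $X$ has $\widehat w_X(X)=b(X)$ as long as its level is open.

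\begin{lemma}\label{lem:hier}
The following hold at all times.
\begin{enumerate}
\item[(a)] If a saturated cluster $X$ is partitioned into pieces $A,A'$, then $w(A:A')\ge b(X)-b(A)-b(A')-M$.
\item[(b)] If $X$ is saturated, then $|w(E(X))-b(X)|\le M(|X|-1)$.
\item[(c)] If $Z$ is an admissible piece of a cluster, then $w(E(Z))\le b(Z)+M|Z|$.
\item[(d)] Let $Y$ be a block and $Z$ a piece of the same cluster, with $Y\cap Z=\varnothing$ and $Y\cup Z$ admissible. If $|Y|\ge2$ or $b(Y)=0$, then
\[
w(E(Y\cup Z))-w(E(Y))\le b(Y\cup Z)-b(Y)+M|Z|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
After a level closes, the blocks of its cluster never change, and the weight of any subset of the level changes by at most $M$. While $L(X)$ is open,
\[
w(A:A')=\widehat w_X(X)-\widehat w_X(A)-\widehat w_X(A')\ge b(X)-b(A)-b(A'),
\]
and (a) follows. In the same way, we always have $\widehat w_X(A)\le b(A)+M$ for admissible pieces $A$, and $|\widehat w_X(X)-b(X)|\le M$ for saturated $X$.

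For a piece $A$, the difference $w(E(A))-\widehat w_X(A)$ is the sum of $w(E(Y))-b(Y)$ over its non-singleton blocks $Y$. Since a cluster has at least two blocks, (b) follows by induction on $|X|$. By (b), the blocks of a piece $Z$ contribute at most $M(|Z|-1)$ to this difference, which gives (c). For (d), apply the same calculation to $Y\cup Z$; the error belonging to $Y$ cancels.
\end{proof}

\subsection{The Two Budgets}
For $\varnothing\ne A\subsetneq W$ define
\[
r(A)=\min\Bigl\{\max_{u\in A}d(u),\ \max_{v\notin A}d(v)\Bigr\},\qquad
\varphi(A)=\max\Bigl\{r(A),\ k-\Lambda+\frac{\Lambda|A|(n-|A|)}{n}\Bigr\}.
\]
Then $\varphi(A)=\varphi(W\bs A)$, and Lemma~\ref{lem:bag}(a,b) gives $d(A)\ge\varphi(A)$. We claim that for every partition of $W$ into three nonempty sets $X,Z,Z'$,
\begin{equation}\label{eq:phi}
\varphi(Z)+\varphi(Z')-\varphi(X)\ \ge\ k-\Lambda+\frac{\Lambda|Z||Z'|}{n}.
\end{equation}
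Suppose first that $\varphi(X)=r(X)$. Since $r(X)\le\max\{r(Z),r(Z')\}$, we may assume $\varphi(X)\le\varphi(Z)$, and $\varphi(Z')$ alone is at least the right-hand side. Otherwise $\varphi(X)$ equals the second term in its definition, and \eqref{eq:phi} follows from the identity
\[
|Z|(n-|Z|)+|Z'|(n-|Z'|)-|X|(n-|X|)=2|Z||Z'|.
\]

Fix a vertex $h$ of maximum degree in $Q$. The \emph{first budget} has $U=W$. Its admissible sets are those of size at most $4n/5$, and
\[
b(A)=\frac q2\Bigl(\sum_{v\in A}d(v)-\varphi(A)\Bigr)+\eta(|A|-1).
\]
The initial inequalities hold because $2|E(A)|=\sum_{v\in A}d(v)-d(A)$. For $v\ne h$ we have $\varphi(\{v\})=d(v)$, so $b(\{v\})=0$.

The \emph{second budget} is used only if $h$ is compound. It has $U=W\bs\{h\}$, and all nonempty subsets of $U$ are admissible. By Lemma~\ref{lem:bag}(c) we can choose $t$ edge-disjoint spanning trees of $Q-h$. Let $d'$ denote degrees in the remaining edges of $Q-h$, and put
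\[
b(A)=q\Bigl(t(|A|-1)+\frac12\sum_{v\in A}d'(v)\Bigr).
\]
Initially $w(E(A))\le b(A)$, with equality for $A=U$.

\begin{prop}\label{prop:good}
Suppose that so far (R1)--(R3) have been followed for these budgets, and that so far $|w(\delta(v))-q\,d(v)|\le D+1$ for all $v\in W$. Then $w$ is $\kappa$-good at $N$, where
\[
\kappa=\frac q2(k-\Lambda)-M-1 .
\]
\end{prop}
\begin{proof}
\emph{Step 1: If $T$ splits a saturated cluster $X$ of either hierarchy, then the edges of $\delta(T)$ inside $X$ have weight at least $\kappa$.}

Replacing $X$ by a minimal split cluster inside it, we may assume that $T$ divides $X$ into two pieces $A$ and $A'$. For the first budget, \eqref{eq:phi} gives
\[
b(X)-b(A)-b(A')=\frac q2\bigl(\varphi(A)+\varphi(A')-\varphi(X)\bigr)+\eta\ \ge\ \kappa+M.
\]
For the second budget, this quantity equals $qt\ge\kappa+M$. Now apply Lemma~\ref{lem:hier}(a).

In the second hierarchy $U$ is saturated, so this proves (ii) for $c=h$. The rest of the proof concerns only the first hierarchy.

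\medskip\noindent
\emph{Step 2: Every cluster other than $W$ has at most $3n/5$ vertices.}

We have $w(\delta(Z))=\sum_{v\in Z}w(\delta(v))-2w(E(Z))$. So for every admissible piece $Z$, Lemma~\ref{lem:hier}(c) gives
\begin{equation}\label{eq:piece}
w(\delta(Z))\ge q\varphi(Z)-(D+1+2M)|Z|-2\eta(|Z|-1).
\end{equation}
Suppose that a cluster $A$ with $|A|>3n/5$ is created, and consider the first moment this happens. Then $A$ is a block of $W$, so $Z=W\bs A$ is an admissible piece of $W$. By Lemma~\ref{lem:hier}(b),
\[
w(\delta(A))\le q\varphi(A)+(D+1+2M)|A|-2\eta(|A|-1).
\]
Comparing this with \eqref{eq:piece} gives $2\eta(|A|-|Z|)\le(D+1+2M)n$. But $|A|-|Z|>n/5$, so this contradicts \eqref{eq:const}.

\medskip\noindent
\emph{Step 3: If $Y$ is a cluster other than $W$ and $\{h\}$, then every cut of $Q-Y$ has weight at least $\kappa$.}

Let $(P,P')$ be a cut of $Q-Y$. If it splits a cluster disjoint from $Y$, we are done by Step~1, so assume that it does not. Let $Y=Y_0\subsetneq Y_1\subsetneq\dots\subsetneq Y_m=W$ be the clusters containing $Y$. Let $j<m$ be the largest index for which both $Z=P\bs Y_j$ and $Z'=P'\bs Y_j$ are nonempty.

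After possibly exchanging $Z$ and $Z'$, we claim that $Z$ is a piece of $Y_{j+1}$ and $|Z'|\ge n/5$. If $j+1=m$, then both sets are pieces of $W$, and by Step~2 the larger has at least $n/5$ vertices. If $j+1<m$, then by the choice of $j$ one of the sets contains $W\bs Y_{j+1}$. This set has at least $2n/5$ vertices, and the other is a piece of $Y_{j+1}$. This proves the claim.

In particular $Y_j\cup Z$ is admissible. Using Lemma~\ref{lem:hier}(c,d), then $\varphi(Y_j\cup Z)=\varphi(Z')$, and then \eqref{eq:phi}, we get
\begin{align*}
w(Z:Z')&=\sum_{v\in Z}w(\delta(v))-w(E(Z))-\bigl(w(E(Y_j\cup Z))-w(E(Y_j))\bigr)\\
&\ge q\sum_{v\in Z}d(v)-b(Z)-b(Y_j\cup Z)+b(Y_j)-(D+1+2M)|Z|\\
&\ge\frac q2\bigl(\varphi(Z)+\varphi(Z')-\varphi(Y_j)\bigr)-\gamma|Z|\\
&\ge\frac q2(k-\Lambda)+\Bigl(\frac{\Lambda}{30}-\gamma\Bigr)|Z|\ \ge\ \kappa .
\end{align*}
Since $E(Z:Z')\subseteq E(P:P')$, this proves Step~3. Taking $Y=\{c\}$ proves (ii) for all $c\ne h$.

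\medskip\noindent
\emph{Step 4: Every cut of $Q$ has weight at least $2\kappa$.}

Let $\varnothing\ne T\subsetneq W$, and let $X$ be a minimal cluster split by $T$, possibly $W$ itself. If $T$ also splits $W\bs X$, then Steps~1 and~3 give weight $\kappa$ inside $X$ and weight $\kappa$ inside $W\bs X$.

Otherwise, one of $T$ and $W\bs T$ is a piece $Z$ of $X$ with $|Z|\le3n/5$. Here we use Step~2 if $X\ne W$, and we take the smaller side if $X=W$. By \eqref{eq:piece},
\[
w(\delta(T))\ge q\varphi(Z)-\gamma|Z|\ge q(k-\Lambda)+\Bigl(\frac{2\Lambda}{15}-\gamma\Bigr)|Z|\ge2\kappa.\qedhere
\]
\end{proof}

\section{Rounding}\label{sec:round}
We now round a vector $x\in[0,1]^E$, starting from $x_e=p$ for all $e$. The red weights are $x$, with $q=p$, and the blue weights are $1-x$, with $q=1-p$. Each bag therefore carries at most four hierarchies. Let $F$ be the current set of fractional edges. Only edges of $F$ will change, so $F$ can only shrink.

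A tree edge $g$ is \emph{active} if $|F\cap\delta_g|>D$. For each active $g$ we maintain
\begin{equation}\label{eq:tree}
\lfloor p|\delta_g|\rfloor\le x(\delta_g)\le\lceil p|\delta_g|\rceil ,
\end{equation}
and we call $g$ \emph{tight} if it is active and one of these inequalities is an equality. Once $g$ is inactive, $x(\delta_g)$ can change by at most $D$. Hence at all times
\begin{equation}\label{eq:deg}
\bigl|x(\delta_g)-p|\delta_g|\bigr|\le D+1\qquad\text{for every tree edge }g.
\end{equation}
This is the degree hypothesis of Proposition~\ref{prop:good}, for every bag and both colours.

Deleting the active edges divides $\T$ into \emph{regions}. For a region $K$, let $\deg(K)$ be the number of active edges incident with it. Let $e(K)$ be the sum of the $F$-degrees of the vertices of $G$ that lie in $K$, so that $\sum_K e(K)=2|F|$. The region is \emph{light} if $\deg(K)=2$ and $e(K)\le D$. As soon as a bag lies in a light region, we \emph{retire} it: its hierarchies are discarded and never consulted again. This does little harm.

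\begin{lemma}\label{lem:retire}
Let $A,A'$ be disjoint vertex sets of $Q_N$. At any time after $N$ is retired, $x(A:A')$ is within $4D+2$ of its value at retirement.
\end{lemma}
\begin{proof}
Consider the moment of retirement. Let $K$ be the light region containing $N$, and let $g,g'$ be its active edges. At most $D$ fractional edges have an end in $K$. Every other fractional edge of $Q_N$ lies in $P=F\cap\delta_g\cap\delta_{g'}$. The paths in $\T$ that join the ends of the edges of $P$ all take the same route through $K$. So $E(A:A')$ contains either all of $P$ or none of it.

By \eqref{eq:deg}, $x(\delta_g)$ subsequently changes by at most $2(D+1)$. All edges of $(F\cap\delta_g)\bs P$ have an end in $K$, so $x(P)$ changes by at most $3D+2$. Adding $D$ for the edges with an end in $K$ gives the bound.
\end{proof}

The following count shows that the rounding never gets stuck.

\begin{lemma}\label{lem:count}
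Suppose that $F\ne\varnothing$, that all bags in light regions are retired, and that every open level has more than $M$ fractional edges. Then there is a nonzero $y\in\mathbb R^E$, supported on $F$, such that $y(\delta_g)=0$ for every tight tree edge $g$, and $y(L)=0$ for every open level $L$ of an unretired bag.
\end{lemma}
\begin{proof}
We show that these equations, restricted to $F$, have rank less than $|F|$.

\emph{Level equations.} For a bag $N$, let $a_N$ be the number of active tree edges at $N$. Let $s_N$ be the number of inactive tree edges $g$ at $N$ with $F\cap\delta_g\ne\varnothing$. Call a vertex of $Q_N$ active if its tree edge is active.

Consider one hierarchy at $N$. An edge lies in the level of the smallest cluster containing both of its ends. In a laminar family, the pairs from a set of $a_N$ vertices have at most $a_N$ different smallest clusters. So at most $a_N$ levels contain an edge between two active vertices. Every other open level has more than $M$ fractional edges that meet inactive vertices. There are at most $Ds_N$ such edges, and the levels are disjoint. Hence $N$ contributes at most
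\[
4\bigl(a_N+\lfloor Ds_N/M\rfloor\bigr)
\]
equations. The floor is zero unless $s_N\ge3$.

Fix a region $K$, and consider the forest of tree edges $g$ that have a node in $K$ and satisfy $F\cap\delta_g\ne\varnothing$. No bag of $K$ has degree one in this forest, since a path of $\T$ joining two vertices of $G$ cannot end at a bag. So the forest has at most $e(K)+\deg(K)$ leaves. In any forest, the degrees that are at least $3$ sum to at most three times the number of leaves. Since $M\ge48D$, the bags of $K$ contribute at most
\begin{equation}\label{eq:levels}
4\deg(K)+\frac{12D}{M}\bigl(e(K)+\deg(K)\bigr)\le 5\deg(K)+\frac{e(K)}4
\end{equation}
equations. If $K$ is light, they contribute none.

If there are no active edges, then there is one region, and \eqref{eq:levels} bounds the rank by $|F|/2$. So assume that there is an active edge.

\emph{Tree equations.} Contracting the regions gives a tree with $\ell\ge2$ leaves. Its edges divide into at most $2\ell-3$ maximal paths whose internal nodes have degree $2$.

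Let $g,g'$ be consecutive tight edges along one such path. The sets $F\cap\delta_g$ and $F\cap\delta_{g'}$ cannot differ in exactly one edge, because $x(\delta_g)$ and $x(\delta_{g'})$ are integers. So either the two equations agree on $F$, or the regions between $g$ and $g'$ satisfy $\sum e(K)\ge2$. The tree equations therefore have rank at most
\begin{equation}\label{eq:treerank}
2\ell-3+\sum_{K:\,\deg(K)=2}\tfrac12\min\{e(K),2\}.
\end{equation}

\emph{Adding up.} We distribute the bounds \eqref{eq:levels} and \eqref{eq:treerank} so that each region $K$ is charged at most $e(K)/2$.
\begin{itemize}
\item A light region is charged its term of \eqref{eq:treerank}, which is at most $e(K)/2$.
\item Any other region of degree $2$ has $e(K)>D$. It is charged at most $1+10+e(K)/4\le e(K)/2$.
\item A region of degree at least $3$ is charged $e(K)/4$. The terms $5\deg(K)$ of these regions total at most $15\ell$, and we pass them to the leaves.
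\item A leaf region has $e(K)>D$, since its tree edge is active. It is charged its own bound $5+e(K)/4$, plus $15$ from the previous item, plus $2$ for the term $2\ell$. The total is $22+e(K)/4\le e(K)/2$.
\end{itemize}
The rank is thus at most $\frac12\sum_K e(K)-3=|F|-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Repeat the following while $F\ne\varnothing$. Retire the bags in light regions, and apply (R2) and (R3) in the other unretired bags until neither rule applies. Then take $y$ from Lemma~\ref{lem:count}, and move $x$ along $y$ or $-y$ as far as the constraints $0\le x\le1$, \eqref{eq:tree} and (R1) allow.

In both directions the step has positive finite length. Indeed, the nominal weight of a single block, or of a whole cluster with an open level, is unaffected by the move. All other inequalities in (R1) are strict, because (R2) does not apply.

At the end of the step, an edge has become integral, or an active tree edge has become tight, or a new piece meets its budget. Integral edges stay integral, and a tight tree edge stays tight for as long as it is active. In the third case, (R2) adds a cluster, unless the level is first closed or the bag retired. Each of these events can happen only a bounded number of times, so the process ends with an integral $x$. Colour an edge red if $x_e=1$ and blue otherwise.

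Fix a colour. By Proposition~\ref{prop:good} and \eqref{eq:deg}, its weights are $\kappa$-good at each bag until that bag is retired or the process ends. By Lemma~\ref{lem:retire}, the final weights are $(\kappa-4D-2)$-good at every bag. By Lemma~\ref{lem:glue}, the number of edges of this colour in any cut of $G$ is at least
\[
2(\kappa-4D-2)=qk-q\Lambda-2M-8D-6\ \ge\ qk-C .
\]

For the last assertion of the theorem, choose between $y$ and $-y$ at random in each step, with probabilities that make the expected displacement zero. The number of steps is bounded, so the final value of each $x_e$ has expectation $p$.
\end{proof}

\section{Consequences}\label{sec:cons}
\begin{proof}[Proof of Corollary~\ref{cor:many}]
We show by induction on $m$ that each part can be made $(k/m-3C+3C/m)$-edge-connected. The case $m=1$ is trivial. For $m\ge2$, apply Theorem~\ref{thm:main} with $p=\lfloor m/2\rfloor/m$. For each $m'\in\{\lfloor m/2\rfloor,\lceil m/2\rceil\}$, divide the corresponding subgraph, which is $(m'k/m-C)$-edge-connected, into $m'$ parts. Each resulting part has edge-connectivity at least
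\[
\frac km-\frac C{m'}-3C+\frac{3C}{m'}\ \ge\ \frac km-3C+\frac{3C}m,
\]
since $m'\le2m/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unequal}]
Let $\beta=B+2C$, and start with a $k_0$-edge-connected graph, where $k_0\ge3\beta/2$. While $k_i>3\beta$, use Theorem~\ref{thm:main} to set aside a $(k_i/3-C)$-edge-connected spanning subgraph. The rest is $k_{i+1}$-edge-connected, where
\[
k_{i+1}=\tfrac23k_i-C\ge\tfrac32\beta .
\]
This stops after $j\le\log_{3/2}(k_0/\beta)$ rounds. Now split the remaining graph with $p=\beta/k_j\in[\frac13,\frac23]$. The first part is $B$-edge-connected. The second part, together with everything set aside, has edge-connectivity at least
\[
(k_j-\beta-C)+\sum_{i<j}(k_i-k_{i+1}-2C)=k_0-B-3C-2Cj .
\]
Take $k_0=A+B+200C(1+\ln(A/B))$. Then $k_0/\beta\le(2+200C)A/B$, so $2Cj\le 100C+5C\ln(A/B)$, and the displayed quantity is at least $A$.
\end{proof}

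By the argument in~\cite{Pri}, Theorem~\ref{thm:main} also gives a new proof that the cut LP for $k$-ECSM has integrality gap $1+O(1/k)$. The constant is far worse than those in~\cite{HKZ,KS,NC}.

\subsection{Discussion}
Three questions are left open.

First, we do not obtain the constant $2$ of DeVos, and we do not know whether the logarithm in Corollary~\ref{cor:unequal} can be removed. It can be removed for bounded $B$, by~\cite{OAI}. Our proof needs $p$ to stay away from $0$ and $1$ because the surplus $q\Lambda$ per vertex must outweigh the rounding errors.

Second, we make no claim about running time. Detecting a piece that meets the first budget resembles a sparsest cut problem.

Third, large cuts are only guaranteed about $k/2$ edges of each colour. The proof does not show that they are divided proportionally, which is a separate conjecture of~\cite{KOY}.

\end{document}
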